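\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathfrak A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\bE}{\mathbb E}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Circuits of logarithmic depth for gapped ground states:\\ an optimal bound in every dimension}
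\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider quantum spin systems with finite-range interactions and a unique gapped ground state on a $d$-dimensional lattice of $n$ sites. We prove that every ground state joined to a product state by a gapped path can be prepared, up to an error $\eps$ in norm, by a geometrically local circuit of two-qubit gates of depth $O(\log(n/\eps))$. The circuit uses $\mathrm{polylog}(n/\eps)$ ancillas per site and returns them to their initial state. The same bound holds for gapped paths that start from a locally gapped, frustration-free state with local topological order, and for all stably gapped paths. It is optimal in every dimension.

\noindent
The proof reduces a change of the Hamiltonian in a block of logarithmic diameter to time evolutions of logarithmic duration. These are implemented with exponential accuracy and only a \emph{constant} overhead in depth. To this end the evolution is factorized into local rotations on a sequence of scales, and the rotations are performed by a probabilistic procedure whose rare failures can be repaired exactly.
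\end{abstract}

\section{Gapped phases, local circuits, and survey of results}

Two ground states belong to the same \emph{gapped phase} if their Hamiltonians are joined by a path of local Hamiltonians whose spectral gap stays open. It is a basic principle that two such states are related by a shallow circuit of local gates \cite{CGW}. Constant depth suffices to reproduce local expectation values to a fixed accuracy \cite{HC}. It does not suffice to approximate the state of $n$ spins in norm, because a circuit has a strict light cone and correlations have exponential tails. This paper determines the depth needed for an approximation in norm, when ancillas are allowed. It is of order $\log(n/\eps)$, where $\eps$ is the error.

We first describe earlier work. Quasi-adiabatic continuation \cite{HW,BMNS} relates the two states by a quasi-local unitary. This unitary can be approximated by a bounded number of layers of gates acting on regions of polylogarithmic size \cite{CP}. Ge, Moln\'ar and Cirac \cite{GMC} obtained circuits of elementary gates of polylogarithmic depth for injective projected entangled pair states (PEPS) with uniformly gapped parent Hamiltonians. In one dimension, Malz, Styliaris, Wei and Cirac \cite{MSWC} proved that depth $O(\log(n/\eps))$ suffices for normal matrix product states, and that depth $\Omega(\log n)$ is necessary. Highly injective PEPS can be prepared in logarithmic time by dissipative dynamics \cite{BSCT}. Both logarithmic bounds use an exact tensor network representation of the state, which a general ground state does not have.

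For general Hamiltonians one has to simulate time evolution. To resolve the gap with accuracy $\eps/n$, one evolves for a time $T$ of order $m:=\log(n/\eps)$. The algorithm of Haah, Hastings, Kothari and Low \cite{HHKL} has depth $T\,\mathrm{poly}(m)$. Shen, Wu, Yao, Yuan and Zhang \cite{SWYYZ} reduced this to $O(Tm)$, which is $O(m^2)$ here, and a further reduction is announced in \cite{Se}. The parallel algorithm of \cite{ZWY} has depth polylogarithmic in $m$ at fixed $T\|H\|$, but its depth grows with $T\|H\|$. We need depth $O(T)$ at $T\approx m$. As far as we know, this was not available with any polynomial number of ancillas, and logarithmic depth was not known even for general weakly interacting ground states in dimension $d\ge2$.

\subsection{Hamiltonians and circuits}

Let $\Lambda=\{1,\dots,N\}^d$ and $n=N^d$. Each site carries $q$ qubits. Distances refer to the maximum norm, $B(x,r)\subseteq\Lambda$ is the ball of radius $r$ about $x$, and $\cA(X)$ is the algebra of operators supported in $X$. A \emph{Hamiltonian} is a sum
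\begin{equation}\label{ham}
H=\sum_{x\in\Lambda}h_x,\qquad h_x=h_x^*\in\cA(B(x,R)),\qquad \|h_x\|\le J .
\end{equation}
A self-adjoint operator is \emph{$\gamma$-gapped} if its lowest eigenvalue is simple and lies at least $\gamma$ below the rest of the spectrum. A \emph{gapped path} is a family $H(s)$, $0\le s\le1$, of $\gamma$-gapped Hamiltonians whose terms are continuously differentiable, with $\|\partial_sh_x(s)\|\le J$. Its ground states are denoted by $\psi(s)$.

A \emph{circuit} is a sequence of layers, each consisting of arbitrary one- and two-qubit unitary gates on disjoint qubits. Its \emph{depth} is the number of layers. It may use ancilla qubits, whose initial state is denoted by $0$. A circuit is \emph{local} if every ancilla is assigned to a site and every gate acts within one site or on two nearest-neighbor sites. Gates within a site are counted in the depth like all others. A circuit $V$ \emph{maps $\psi$ to $\psi'$ with error $\eps$} if
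\[
\|V(\psi\otimes0)-\psi'\otimes0\|\le\eps
\]
for a suitable choice of the phase of $\psi'$.

\begin{defn}\label{regular}
A unit vector $\Omega$ is \emph{regular} if there are a $\gamma$-gapped Hamiltonian $\sum_xp_x$, with $0\le p_x\le1$ and $p_x\Omega=0$, and a constant $\kappa_0\ge1$ with the following property. Let $\sP_{x,r}$ be the projection onto the common kernel of the $p_y$ with $y\in B(x,\kappa_0r)$. Then, for all $x$ and all integers $r\ge1$,
\begin{align}
1-\sP_{x,r}&\le\kappa_0r^{\kappa_0}\sum_{y\in B(x,\kappa_0r)}p_y,\label{localgap}\\
\|O\sP_{x,r}\|&\le\|O\Omega\|+\kappa_0e^{-r/\kappa_0}\|O\|\qquad\text{for }O\in\cA(B(x,r)).\label{ltqo}
\end{align}
\end{defn}

These are conditions of local gap and local topological order of the kind introduced in \cite{BHM,MZ}. Every product state $\bigotimes_x\Omega_x$ is regular, with $p_x=1-|\Omega_x\rangle\langle\Omega_x|$ and $\gamma=\kappa_0=1$. So is the unique ground state of a frustration-free commuting projector model whose local ground states are locally indistinguishable.

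\subsection{Main result}

The following theorem is proved in Section \ref{sec-main} (Theorem \ref{main} and Proposition \ref{lower}).

\begin{mainthm}
Let $H(s)$ be a gapped path that satisfies at least one of the following conditions.
\begin{enumerate}
\item[(A)] The state $\psi(0)$ is a product state or, more generally, is regular.
\item[(B)] The path is stably gapped: there is $\eta>0$ such that, for every $s$, every Hamiltonian of range $R$ with $\max_x\|h_x-h_x(s)\|\le\eta$ is $\gamma$-gapped.
\end{enumerate}
Then, for every $\eps\in(0,\frac12]$, there is a local circuit of depth at most
\[
C\log(n/\eps),
\]
with at most $C\log^C(n/\eps)$ ancillas per site, that maps $\psi(0)$ to $\psi(1)$ with error $\eps$. The constant $C$ depends only on $d,q,R,J,\gamma$ and on $\kappa_0$ or $\eta$.

In every dimension there is a path satisfying (A) and (B) for which every local circuit with error $\eps\le\frac14$, with any number of ancillas, has depth at least $c\min\{N,\log(n/\eps)\}-C$.
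\end{mainthm}

Case (A) covers the entire trivial phase and requires nothing of the path beyond its gap. Case (B) requires no solvable point in the phase. Three questions remain open. We do not know whether a bounded number of ancillas per site suffices; the constructions in \cite{MSWC,SWYYZ} are more economical in this respect. We prove nothing about paths that satisfy neither (A) nor (B). Finally, we prove that the circuit exists, and do not bound the classical cost of finding its gates.

\medskip\noindent
{\bf Organization of the paper.} Section \ref{sec-outline} explains the construction and lists the results we quote. In Section \ref{sec-fact} we factorize the evolution over a short time. In Section \ref{sec-sim} we implement the factors and obtain Theorem \ref{sim}, which is the main technical result. Section \ref{sec-move} turns time evolutions into circuits that change the ground state. In Section \ref{sec-main} we control the gaps of the intermediate Hamiltonians and prove the main result. Three auxiliary lemmas are collected in the Appendix.

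\medskip\noindent
{\bf Notation}

\smallskip\noindent
1) The letters $C,c$ denote positive constants whose values may change. They depend on the fixed parameters of the statement at hand, but never on the volume, the accuracy, or the scale index $j$. Auxiliary Hamiltonians may have other, fixed, values of $q,R,J,\gamma$.

\smallskip\noindent
2) A \emph{box} is a product of intervals in $\Lambda$. The set $X^{+r}$ is the $r$-neighborhood of $X$ in $\Lambda$. The operator $H_Y$ is the sum of the $h_x$ with $B(x,R)\subseteq Y$.

\smallskip\noindent
3) $\bE_{x,r}$ is the normalized partial trace over the complement of $B(x,r)$.

\smallskip\noindent
4) A circuit is subject to no geometric constraint unless it is called local.

\section{Outline of the construction}\label{sec-outline}

\subsection{Changing the Hamiltonian in one block}

Suppose that two gapped Hamiltonians $H,H'$, with ground states $\psi,\psi'$ and ground-state energies $E,E'$, differ only in a block of diameter $O(m)$. Let $V_0$ be a crude circuit that maps $\psi$ to $\psi'$ with error $\frac13$. It can be built in depth $\mathrm{polylog}(m)$ by changing one term at a time, as in \cite{GMC}. Consider
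\[
\sM=\int w(t)\,e^{-it(H'-E')}\,\langle0|V_0|0\rangle\,e^{it(H-E)}\,dt,
\]
where $w$ is a Gaussian of variance $O(m)$. Gaussian filters are a standard tool for gapped systems; see \cite{HW,DS}. Up to errors $e^{-m}$, the operator $\sM$ is supported within distance $O(m)$ of the block, involves only times $|t|=O(m)$, and has $(\psi,\psi')$ as a pair of singular vectors. A single round of oblivious amplitude amplification \cite{BCCKS} then maps $\psi$ to $\psi'$. No reflection about a ground state is needed.

All the qubits involved can be moved to one site in depth $O(m)$. It therefore suffices to simulate the time evolution by a circuit without geometric constraints.

\subsection{Time evolution on a sequence of scales}

For a small constant $\tau$ we write $e^{-i\tau H}=W_0W_1\cdots W_{j-1}\cE_j$. The factor $W_l$ is a product of Pauli rotations of diameter $O(2^l)$, with angles of order $(C\tau)^{2^l}$. The remainder $\cE_j$ is expanded in Pauli strings and compensated by a linear combination of unitaries, as is done for product formulas in \cite{ZSJZ,SWYYZ}.

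The number of scales is unbounded, so no scale may cost a constant factor in depth. In particular, we cannot use amplitude amplification on each scale. Instead, we perform each rotation with the probabilistic gadget of \cite{CGMSY}, which acts on the data only through a controlled Pauli string. The strings of all scales are multiplied together beforehand, so that a time step takes only two layers. A gadget fails rarely, and with a probability that does not depend on the data. As in \cite{CGMSY}, a failure is repaired by undoing and redoing part of the evolution. We organize the repairs in nested cells of space-time, in such a way that the relative delays are summable over the scales.

\subsection{Paths that are not known to be stable}

Changing the Hamiltonian block by block produces inhomogeneous Hamiltonians. They are gapped under (B). Under (A) we first add a finite-range approximation of the terms $p_x$, transported along the path. This makes the path stable. The added terms are then reduced to strength $m^{-d-1}$ along slowly varying profiles. The rest is removed by an argument that needs gaps only for homogeneous perturbations and for perturbations in finitely many blocks.

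\subsection{Results from the literature}\label{known}

\noindent
{\bf (K1)} \emph{Lieb--Robinson bound} \cite{NSY}. For a Hamiltonian $H$, for $O\in\cA(X)$ and for $Y\supseteq X^{+\ell}$,
\[
\|e^{itH}Oe^{-itH}-e^{itH_Y}Oe^{-itH_Y}\|\le C|X|\,\|O\|\,e^{C|t|-\ell}.
\]

\noindent
{\bf (K2)} \emph{Clustering} \cite{HK,NS}. Write $\Cov(O,O')=\langle OO'\rangle-\langle O\rangle\langle O'\rangle$. In the ground state of a $\gamma$-gapped Hamiltonian, for $O\in\cA(X)$ and $O'\in\cA(X')$,
\[
|\Cov(O,O')|\le C|X||X'|\,\|O\|\|O'\|\,e^{-c\dist(X,X')}.
\]

\noindent
{\bf (K3)} \emph{Quasi-locality} \cite{NSY}. A family $(O_x)_{x\in\Lambda}$ of self-adjoint operators is \emph{quasi-local} if $\|O_x\|\le C$ and $\|O_x-\bE_{x,r}O_x\|\le Ce^{-cr^\vartheta}$ for some $\vartheta>0$. Let $U(t)$ be generated by the sum of a family that is quasi-local, uniformly in time. If $(O_x)$ is quasi-local, then
\[
\|(1-\bE_{x,r})(U(t)^*O_xU(t))\|\le Ce^{C|t|-cr^{\vartheta'}}
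\]
for some $\vartheta'>0$, and likewise with $U$ and $U^*$ exchanged. Hence quasi-locality is preserved by evolution for a bounded time, and by integration over time against a weight with stretched-exponential tails. The new constants depend only on the old ones.

\smallskip\noindent
{\bf (K4)} \emph{Spectral flow} \cite{HW,BMNS}. Let $G(u)$ be a continuously differentiable family of $\gamma$-gapped operators. Fix an even real function $f$ with $\int f=1$ and $|f(t)|\le Ce^{-\sqrt{|t|}}$, whose Fourier transform is supported in $(-\gamma,\gamma)$. Put
\[
\mathcal F_u(O)=\int f(t)\,e^{itG(u)}Oe^{-itG(u)}dt,\qquad
\mathcal J_u(O)=\int f(t)\int_0^te^{it'G(u)}Oe^{-it'G(u)}dt'\,dt .
\]
The solution of $\partial_uU=i\mathcal J_u(\partial_uG)U$, $U(0)=1$, maps the ground state of $G(0)$ to that of $G(u)$. The latter is an eigenvector of every $\mathcal F_u(O)$. Since $i[G,\mathcal J_u(O)]=\mathcal F_u(O)-O$, we have
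\begin{equation}\label{flow}
\partial_u(U^*GU)=U^*\mathcal F_u(\partial_uG)U .
\end{equation}

\noindent
{\bf (K5)} \emph{Weak coupling} \cite{Y,DFPR}. Consider a sum of on-site terms, each of which is $1$-gapped on its site. If terms of range $R$ and of sufficiently small norm are added, the result is $\frac12$-gapped. The threshold does not depend on $N$.

\smallskip\noindent
{\bf (K6)} \emph{Parallel computation.} Sorting, prefix sums, pointer jumping, table look-up and arithmetic have Boolean circuits of polynomial size and polylogarithmic depth \cite{KR}. Such circuits can be run reversibly, with their work space erased, within bounds of the same form. Any state of $l$ qubits can be prepared exactly in depth $O(l)$ with $O(2^l)$ ancillas \cite{ZLY}.

\section{Factorization of $e^{-i\tau H}$ into local rotations}\label{sec-fact}

In this section and the next, $H$ is a Hamiltonian on an arbitrary box with at most $M$ sites. Scalars only contribute a global phase, so we assume that every $h_x$ is traceless.

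A \emph{string} is a tensor product of Pauli matrices and identities. Let $|O|_1$ be the sum of the moduli of the coefficients of $O$ in the basis of strings. This norm is submultiplicative. Put $n_R=(2R+1)^d$. Let $\cP(x,k)$ be the set of strings $P\ne1$ whose support lies in some connected set of at most $n_Rk$ sites containing $x$. Such a set is covered by a lattice walk of length at most $2n_Rk$, so $|\cP(x,k)|\le C^k$. Anticommuting strings have intersecting supports. Therefore
\begin{equation}\label{closure}
P\in\cP(x,k),\ P'\in\cP(x',k')\quad\Longrightarrow\quad i[P',P]=0\ \text{ or }\ i[P',P]\in\pm2\,\cP(x,k+k').
\end{equation}

\subsection{The iteration}

We remove the terms of the generator by conjugation with local unitaries of growing support, a technique used for block-diagonalization in \cite{DFPR}. The order in $\tau$ doubles at each step, as in Fer's product expansion \cite{F}.

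\begin{lem}\label{fact}
There are a constant $C_1$ and, for each $j\ge0$, an ordered product of rotations
\[
W_j(\tau)=\prod_ge^{-i\theta_g(\tau)P_g},\qquad
\theta_g(\tau)=\sum_{2^j\le k<2^{j+1}}\theta_{g,k}\tau^k,\qquad\theta_{g,k}\in\mathbb R,
\]
with the following properties. The labels are the triples $g=(j,x,P_g)$ with $P_g\in\cP(x,2^{j+1})$. We call $j$ the level and $x$ the anchor of $g$.
\begin{enumerate}
\item[(a)] $\theta_{g,k}=0$ unless $P_g\in\cP(x,k)$. The sum of $|\theta_{g,k}|$ over the labels with given level and anchor is at most $C_1^k$. The sum of $\theta_{g,1}P_g$ over level $0$ equals $H$.
\item[(b)] Consider a sequence of rotations of $W_j$ that respects their order and in which consecutive rotations share a site. The union of their supports has diameter at most $C2^j$.
\item[(c)] If $\cE_j(\tau)$ is defined by $e^{-i\tau H}=W_0\cdots W_{j-1}\cE_j$, then $i(\partial_\tau\cE_j)\cE_j^*=O(\tau^{2^j-1})$ as $\tau\to0$.
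\end{enumerate}
\end{lem}

\begin{proof}
A \emph{generator of order $r$} is a sum $K=\sum_xK_x$ with $K_x=\sum_{k\ge r}\tau^{k-1}K_{x,k}$, where $K_{x,k}$ is a real linear combination of $\cP(x,k)$. Put
\[
\|K\|_\rho=\max_x\sum_k\rho^k|K_{x,k}|_1 .
\]
We show by induction that $i(\partial_\tau\cE_j)\cE_j^*$ is a generator $K$ of order $r=2^j$ with $\|K\|_{\rho_j}\le e_j:=2^{-(d+1)j}e_0$, for radii $\rho_j$ that are bounded below. For $j=0$ take $K_x=h_x$, $\rho_0=1$ and $e_0=C$.

Given $K$, let $k\theta_{g,k}$ be the coefficient of $P_g$ in $K_{x,k}$, for $r\le k<2r$. Tile the lattice by cubes of side $4n_Rr$, and color the cubes with $2^d$ colors according to the parities of their coordinates. Order the rotations by the colors of their anchors, and arbitrarily within a color. Rotations anchored in different cubes of one color have disjoint supports. A sequence as in (b) thus visits at most one cube of each color, which proves (b).

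Let $W_{>g}$ be the product of the factors to the right of $g$. The generator of $\cE_{j+1}=W_j^*\cE_j$ is $\widetilde K=W_j^*KW_j-iW_j^*\partial_\tau W_j=\sum_x\widetilde K_x$, where
\begin{equation}\label{newK}
\widetilde K_x=W_j^*K_xW_j-\sum_{g\text{ with anchor }x}(\partial_\tau\theta_g)\,W_{>g}^*P_gW_{>g}.
\end{equation}
Expand the conjugations in commutators. Among the terms without a commutator, those of order less than $2r$ cancel. Every other term has order at least $2r$. By \eqref{closure}, $\widetilde K$ is a generator of order $2r$.

By (b), the conjugation of a string $P\in\cP(x,k)$ involves only rotations anchored within distance $Cr$ of its support. There are at most $Ckr^d$ such anchors. Hence the Taylor series of $W_j^*PW_j$, measured in $|\cdot|_1$ at radius $\rho_j$, is bounded by $\exp(C_0kr^de_j)$ for a constant $C_0$. The same holds with $W_{>g}$ in place of $W_j$. With $\rho'=\rho_j\exp(-C_0r^de_j)$, formula \eqref{newK} gives $\|\widetilde K\|_{\rho'}\le2e_j$. Put $\rho_{j+1}=2^{-(d+2)/(2r)}\rho'$. Since only orders $k\ge2r$ occur,
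\[
\|\widetilde K\|_{\rho_{j+1}}\le2^{-(d+2)}\cdot2e_j=e_{j+1}.
\]
As $\sum_j2^{jd}e_j=2e_0$, all radii are at least $\rho_*=2^{-(d+2)}e^{-2C_0e_0}$. Thus $|K_{x,k}|_1\le e_0\rho_*^{-k}$ at every step, which gives (a).
\end{proof}

In particular, if $0\le C_1\tau\le\frac12$, then for every $j$ and $x$
\begin{equation}\label{angles}
\sum_{g=(j,x,P)}|\theta_g(\tau)|\le2(C_1\tau)^{2^j}.
\end{equation}

\subsection{The remainder as an average of strings}

\begin{lem}\label{remainder}
Fix $\kappa\ge1$ and assume $\kappa^{-1}\log M\le2^j\le\kappa\log M$. There is $\tau_0>0$, independent of $M$ and $j$, such that for $0\le\tau\le\tau_0$
\[
\Big\|\cE_j(\tau)-Z\sum_\xi\pi(\xi)\,i^{e(\xi)}P(\xi)\Big\|\le e^{-4M},\qquad1\le Z\le1+M^{-2}.
\]
Here $\pi$ is a product probability measure on sequences $\xi$ of at most $CM$ bits. The integer $e(\xi)$ and the string $P(\xi)$ are computed by a Boolean circuit of size $M^C$ and depth $C\log^CM$.
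\end{lem}

\begin{proof}
\emph{Expansion.} Regard $W=W_0\cdots W_{j-1}$ as one ordered product. The generator of $\cE_j$ is
\begin{equation}\label{fullK}
\sum_{g\text{ of level }0}\theta_{g,1}W^*P_gW-\sum_g(\partial_\tau\theta_g)\,W_{>g}^*P_gW_{>g}.
\end{equation}
Call a pair $(g,k)$ with $\theta_{g,k}\ne0$ a \emph{letter} of order $k$. There are at most $M^C$ letters, and at most $C^k$ with given anchor and order. Conjugation by the rotation $g$ is the map $\prod_k\exp(i\theta_{g,k}\tau^k\ad P_g)$. Expanding all these exponentials writes \eqref{fullK} as a sum of \emph{monomials}. A monomial is specified by a choice of one of the two sums, a root letter, and a multiset of further letters. Its order $k$ is the sum of the orders of its letters. It is the product of $\tau^{k-1}$, a string, and a real number of modulus at most $C^k$. If it is nonzero, the argument for \eqref{closure} shows that its anchors lie in a connected set of at most $n_Rk$ sites.

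By Lemma \ref{fact}(c), the monomials of each order $k<2^j$ add up to zero, and we discard them. A \emph{word} is a nonempty sequence of nonzero monomials of orders $k_1,\dots,k_p\ge2^j$. Its order is $k=k_1+\dots+k_p$. In the Dyson series for $\cE_j$, the time integrals for this word give
\[
(-i)^p\,\tau^k\prod_{l=1}^p(k_1+\dots+k_l)^{-1}.
\]
Hence $\cE_j-1$ is a sum over words. A word of order $k$ contributes a string, times a power of $i$, times a number in $[0,(C\tau)^k]$.

\emph{Encoding.} A connected set of at most $n_Rk$ sites meets at most $C(1+2^{-l}k)$ dyadic cubes of side $2^l$. To see this, cut a covering walk into pieces of length $2^l$. We encode the set of anchors of a monomial scale by scale, starting from a dyadic cube that contains the box. For each cube that contains an anchor, $2^d$ bits record which of its children contain one. This takes $O(k+\log M)=O(k)$ bits. We then list the letters at each anchor, with repetitions and in a fixed order, using $O(k')$ bits for a letter of order $k'$. Finally we mark the root and the choice of the sum. We use self-delimiting codes, concatenate them, and pad the result. In this way each word of order $k$ receives a unique code $z$ of exactly $bk$ bits, where the integer $b$ is a constant.

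Encoding and decoding have polynomial size and polylogarithmic depth for $k\le CM$. Indeed, the set of anchors is processed in $O(\log M)$ rounds of sorting and prefix sums. A concatenation is parsed by finding the end of the item that would start at each position, followed by pointer jumping. We test whether $z$ is a code by decoding and re-encoding it. The contribution of a word is obtained by sorting the letters of each monomial, forming the prefix products of their strings, and multiplying $O(k)$ tabulated numbers. By (K6), this can be done to $CM$ bits of precision within the same bounds.

\emph{Averaging.} Choose a constant integer $b'$ with $2^{-b'2^j}\le\frac12M^{-2}$, and then $\tau_0$ with $C\tau_0\le2^{-b-b'}$. We obtain the absolutely convergent series
\[
\cE_j=1+\sum_{k\ge2^j}2^{-b'k}\,2^{-bk}\sum_{z\in\{0,1\}^{bk}}u(k,z)\,i^{e(k,z)}P(k,z),\qquad0\le u\le1,
\]
where $u=0$ if $z$ is not a code. Keep only the orders with $k-2^j<k_*$, where $k_*$ is a power of two in $[8M,16M]$. Compute $u$ with error at most $2^{-8M}$. Write the result as the average of a sign, obtained by comparing $(1+u)/2$ with a uniformly distributed binary number of $CM$ digits. These two steps cause an error of at most $3\cdot2^{-8M}\le e^{-4M}$.

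Let $Z$ be $1$ plus the sum of the retained weights $2^{-b'k}$. The sequence $\xi$ consists of a bit that selects the term $1$ with probability $1/Z$, the binary digits of $k-2^j$, and uniform bits for $z$ and for the comparison. The weight $2^{-b'k}$ factorizes over the digits of $k-2^j$, so all these bits are independent.
\end{proof}

\section{Time evolution with constant overhead}\label{sec-sim}

\subsection{Networks}

It is convenient to work with measurements and variable running times, and to remove both at the end.

A \emph{network} is a directed acyclic graph whose edges, called wires, can each carry one qubit. Its inputs are data qubits and ancillas in the state $0$. Its nodes are gates, measurements in the computational basis, switches, and merges. The last two occur only in \emph{conditional blocks}, which run a circuit $V$ if some bit, computed from earlier outcomes, equals $1$. This bit is copied once for each qubit of $V$. A switch, controlled by the copy, sends the qubit through $V$ or along a wire that bypasses $V$. A merge joins the two alternatives. The \emph{size} of a network is its number of nodes and wires. The \emph{running time} of a run is the largest number of nodes on a path of wires used in that run.

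A network \emph{realizes} a unitary $U$ if, for every sequence $\omega$ of outcomes, the unnormalized output on the input $\psi$ is
\[
c(\omega)\,U\psi\otimes|r(\omega)\rangle,
\]
where the scalar $c(\omega)$ and the computational basis vector $|r(\omega)\rangle$ do not depend on $\psi$. The running time is a function of $\omega$, and $\omega$ has the law $|c(\omega)|^2$ for every input. If networks realizing several unitaries are composed, their scalars multiply. The composition therefore realizes the product, and the running times of its parts are independent.

\subsection{Frames and cells}

A \emph{frame gate} at a site applies $(\sigma^1)^f(\sigma^3)^{f'}$ to each qubit of the site, where the bits $f,f'$ are held by two control qubits, called frame qubits. Let $F$ be the product of the frame gates at all sites. It has depth two, and the frame qubits can select any string, up to a power of $i$.

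\begin{defn}
A \emph{$j$-evolution of length $L$} is a product of $L$ steps. Each step has its own frame qubits and is obtained from $W_0(\tau)\cdots W_{j-1}(\tau)F$ by omitting an arbitrary set of rotations and frame gates. We regard it as a unitary on the lattice qubits and the frame qubits.
\end{defn}

The next lemma cuts an evolution into pieces of bounded diameter. It matters that the number of rounds is $L+d$, and not a multiple of $L$.

\begin{lem}\label{cut}
A $j$-evolution of length at most $L^2$ is a product of at most $L+d$ rounds. Each round is a product of $j$-evolutions of length at most $L$, called cells, which act on disjoint sets of sites of diameter at most $C2^jL^2$.
\end{lem}

\begin{proof}
In this proof a gate is a rotation or a frame gate. A chain is a time-ordered sequence of gates in which consecutive gates share a site. By Lemma \ref{fact}(b), the union of the supports in a chain has diameter at most $\ell$, for an integer $\ell\le C2^jL^2$. For $\iota=1,\dots,d$ consider the hyperplanes $x_\iota\in4\ell\mathbb Z+\frac12$. Give a gate the mark $\iota$ if it ends a chain, possibly of one element, whose first gate has sites on both sides of such a hyperplane. Its support then lies within distance $\ell$ of that hyperplane.

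Assign a gate of step $t$ to the round $\lceil t/L\rceil+(\text{number of its marks})$. Marks are inherited along chains, so the round does not decrease along a chain. We may therefore reorder the gates by rounds. Two gates of one round that share a site have the same value of $\lceil t/L\rceil$ and the same marks. Define the cells as the connected components of a round under the relation of sharing a site. In a marked direction, a cell stays within distance $\ell$ of one hyperplane. In an unmarked direction, it stays between two consecutive hyperplanes.
\end{proof}

\subsection{Induction on the scale}

Let $L_0$ be a large integer, and define
\begin{equation}\label{scales}
L_j=L_0^{2^j},\qquad\alpha_0=2,\qquad\alpha_{j+1}=(1+d/L_j)\,\alpha_j+3L_j^{-1/2}.
\end{equation}
The sequence $\alpha_j$ is bounded.

\begin{prop}\label{vegas}
There is a constant $L_0$ with the following property. For every $A\ge18d+7$ there is $\tau_0>0$ such that, for $0\le\tau\le\tau_0$ and all $j\ge0$, every $j$-evolution of length at most $L_j$ in a cube of side $L_j^3$ is realized by a network such that
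\begin{enumerate}
\item[(a)] its size is at most $L_j^{C}$;
\item[(b)] its running time is always at most $L_j^{3/2}$;
\item[(c)] its running time exceeds $\alpha_jL_j$ with probability at most $L_j^{-A}$.
\end{enumerate}
\end{prop}

\begin{proof}
A $0$-evolution consists of frame gates and is a circuit of depth at most $2L_0$. Assume the statement for $j$, and put $L=L_j$. Let $U$ be a $(j+1)$-evolution of length at most $L^2$ in a cube of side $L^6$. We take $L_0$ so large that the finitely many quantities below of the form $C^{2^j}$ or $C\log^CL$ are at most $L/4$. These do not involve $A$ or $\tau$. In particular, $U$ contains at most $L^{6d+3}$ rotations.

\emph{Gadgets.} Consider a rotation $e^{-i\theta P}$ of level $j$ in $U$. Absorbing a sign in $P$, we may assume $0\le\theta\le1$. Give it an ancilla and let
\[
\mathsf R=\begin{pmatrix}c_\theta&s_\theta\\ s_\theta&-c_\theta\end{pmatrix},\qquad
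c_\theta^2=\frac{\cos\theta}{\cos\theta+\sin\theta},\qquad s_\theta^2=\frac{\sin\theta}{\cos\theta+\sin\theta}.
\]
Apply $\mathsf R$ to the ancilla, apply $-iP$ controlled by the ancilla, apply $\mathsf R$ again, and measure. The outcomes $0$ and $1$ act on the data as
\begin{equation}\label{gadget}
\frac{e^{-i\theta P}}{\cos\theta+\sin\theta}\qquad\text{and}\qquad\sqrt2\,c_\theta s_\theta\,e^{i\pi P/4},
\end{equation}
respectively. Both are multiples of unitaries. The outcome $1$, which we call a failure, has probability $2c_\theta^2s_\theta^2\le2\theta$. Replace every rotation of level $j$ by its gadget. We move all the first gates $\mathsf R$ to the beginning of $U$, and all the second ones and the measurements to its end.

\emph{Absorption into the frames.} In each step the controlled strings now stand next to the frame gates. Where a frame gate is missing on their supports, insert one with fresh frame qubits in the state $0$. Let $a$ denote the bits in the gadget ancillas and $f$ the frame bits of a step. Then
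\[
\prod_g(-iP_g)^{a_g}\,F(f)=i^{e(a,f)}F(f\oplus l(a)),
\]
where $l$ is linear modulo $2$ and $e$ is a polynomial of degree at most two modulo $4$. Thus the part between the two layers of gates $\mathsf R$ can be performed as follows. For all steps at once, apply the phases $i^{e(a,f)}$ and add $l(a)$ to the frames. Then run the $j$-evolution $U'$ that consists of the frame gates and the rotations of levels less than $j$. Finally add $l(a)$ to the frames again. By (K6), the operations before and after $U'$ have size $L^C$ and depth $C\log^CL$.

\emph{Recursion.} Cut $U'$ by Lemma \ref{cut}. Each cell has length at most $L$ and fits in a cube of side $L^3$. There are at most $(L+d)L^{6d}\le L^{6d+2}$ cells. Realize each of them by the inductive hypothesis.

\emph{Repair.} Let $\omega$ be the outcomes of the gadgets of level $j$. By \eqref{gadget}, the operator applied so far is a scalar multiple of the unitary $U_\omega$ obtained from $U$ by giving each failed rotation the angle $-\pi/4$. The scalar does not depend on the data. We append a conditional block which, if $\omega\ne0$, applies $UU_\omega^{-1}$ gate by gate, with the bits of $\omega$ as controls. Each rotation has depth $O(2^j)$. By Lemma \ref{fact}(b), a chain within one step contains at most $C^{2^j}$ rotations. So the repair has depth at most $C^{2^j}L^2\le L^3/4$. The complete network realizes $U$.

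\emph{Estimates.} Outside the cells and the repair circuit, a path contains at most $L$ nodes. This includes the test of $\omega\neq0$, the switches and the merges. Hence the running time is always at most
\[
(L+d)L^{3/2}+L+L^3/4\le L^3=L_{j+1}^{3/2}.
\]
Call a cell slow if its running time exceeds $\alpha_jL$. If $\omega=0$ and at most two cells are slow, then the running time is at most
\[
(L+d)\alpha_jL+2L^{3/2}+L\le\alpha_{j+1}L_{j+1}.
\]
By independence and \eqref{angles}, the complementary event has probability at most
\[
\big(L^{6d+2-A}\big)^3+4L^{6d+2}(C_1\tau)^{2^j}\le2L^{-2A-1}\le L_{j+1}^{-A},
\]
provided that $4C_1\tau_0\le L_0^{-(2A+6d+3)}$. Finally, if the cells have size at most $L^{C_2}$, the new network has size at most $L^{6d+2+C_2}+L^{C}$, with $C$ independent of $C_2$. This is at most $L_{j+1}^{C_2}$ for a sufficiently large constant $C_2$.
\end{proof}

\subsection{The simulation theorem}

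\begin{thm}\label{sim}
Fix $\delta\in(0,1)$. Let $M\ge2$, let $H$ be a Hamiltonian on a box of at most $M$ sites, and let $|T|\le M$. There is a circuit of depth at most
\[
C\,(|T|+M^\delta)
\]
on at most $M^C$ qubits that applies $e^{-iTH}$, controlled by one qubit, with error at most $e^{-M}$ on every normalized input. The ancillas are returned to $0$ within this error.
\end{thm}

\begin{proof}
We may assume that $T>0$ and that $M$ is large. Choose $j$ with $M^{\delta/4}\le L_j<M^{\delta/2}$. Then $2^j$ is comparable to $\log M$. Put $A=\max\{18d+7,16/\delta\}$, so that $L_j^{-A}\le M^{-4}$. Take $\tau_0$ small enough for Lemma \ref{remainder} and Proposition \ref{vegas}, and put $S=\lceil T/\tau_0\rceil$ and $\tau=T/S$.

Let $U$ be the $j$-evolution of length $S$ in which nothing is omitted. Split it into $\lceil S/L_j^2\rceil$ pieces of length at most $L_j^2$, cut each piece by Lemma \ref{cut}, and realize the cells by Proposition \ref{vegas}. There are at most $CM^2$ cells. With probability at least $\frac12$ none is slow, and then the running time is at most
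\[
\lceil S/L_j^2\rceil\,(L_j+d)\,\alpha_jL_j\le C(T+M^\delta).
\]
Lemma \ref{clock} gives a circuit of depth $C(T+M^\delta)$ with a flag qubit. On the subspace where the flag is $1$, it applies $U$ and leaves the ancillas in a fixed vector $\chi$ with $\|\chi\|^2\ge\frac12$.

For each step, prepare a register in the product state $\sum_\xi\sqrt{\pi(\xi)}\,|\xi\rangle$ of Lemma \ref{remainder}. In parallel for all steps, write the string $P(\xi)$ into the frame, and apply the phase that makes the frame gates act as $i^{e(\xi)}P(\xi)$. Run the circuit for $U$, erase the frames, and invert the preparation of the registers. On the subspace where the flag is $1$ and the registers are $0$, the result is
\[
Z^{-S}(W_0\cdots W_{j-1}\widetilde\cE)^S\psi\otimes\chi,\qquad\|\widetilde\cE-\cE_j\|\le e^{-4M}.
\]
We have $Z^{-S}\|\chi\|\ge\frac12$. One more rotated qubit, projected onto $0$, reduces this factor to exactly $\frac12$. The projected map is then within $CMe^{-4M}$ of one half of the isometry $\psi\mapsto e^{-iTH}\psi\otimes\hat\chi$, where $\hat\chi$ is a fixed unit vector of all the ancillas. By Lemma \ref{amplify}, whose reflections have depth $O(\log M)$, we obtain a circuit $V_1$ with
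\begin{equation}\label{garbage}
\|V_1(\psi\otimes0)-e^{-iTH}\psi\otimes\hat\chi\|\le C\sqrt M\,e^{-2M}\le\tfrac12e^{-M}\qquad(\|\psi\|=1).
\end{equation}

It remains to add the control and to erase $\hat\chi$. Add one qubit to each site, and apply \eqref{garbage} to the Hamiltonian $\sum_x|1\rangle\langle1|_x\otimes h_x$. Copy the control qubit to the added qubits, run $V_1$, and undo the copying. Now take a fresh register of lattice qubits and added qubits, all in the state $0$. This state is invariant under the evolution. By \eqref{garbage}, applying $V_1^*$ to this register and to the old ancillas returns $\hat\chi$ to $0$.
\end{proof}

\section{Local changes of the ground state}\label{sec-move}

\subsection{One block}

\begin{lem}\label{local}
Fix $\kappa\ge1$. Let $\mu\ge2$ and let $X$ be a box of diameter at most $\kappa\mu$. Let $H,H'$ be $\gamma$-gapped Hamiltonians with ground states $\psi,\psi'$, such that $h_x=h'_x$ unless $B(x,R)\subseteq X$. Let $V_0$ be a circuit of depth at most $\kappa\mu$ on the qubits of $X$ and at most $\mu^\kappa$ ancillas, with
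\[
|\langle\psi'\otimes0,V_0(\psi\otimes0)\rangle|\ge\tfrac23 .
\]
\begin{enumerate}
\item[(a)] There is a local circuit of depth at most $C\mu$, with at most $\mu^C$ ancillas and supported in $Y=X^{+C\mu}$, that maps $\psi$ to $\psi'$ with error $e^{-\mu}$.
\item[(b)] Suppose that $\|H'-H\|\le\gamma/4$. Then one can take $V_0=1$. Moreover, let $G,G'$ be $\gamma$-gapped Hamiltonians with ground states $\phi,\phi'$, obtained from $H,H'$ by one and the same change of the terms with $x\notin Y$. If the reduced states of $\phi$ and $\psi$ on $Y$ differ by at most $\zeta$ in trace norm, then the circuit in (a) maps $\phi$ to $\phi'$ with error $C(e^{-\mu}+\sqrt\zeta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $O=\langle0|V_0|0\rangle\in\cA(X)$, and choose the phase of $\psi'$ so that $a=\langle\psi',O\psi\rangle\ge\frac23$. Let $E,E'$ be the ground-state energies and $\Delta=E'-E$. Then $|\Delta|\le\|H'-H\|\le C|X|$. For $\nu\ge2\mu$, let $w$ be the centered Gaussian probability density of variance $8\nu/\gamma^2$. Its Fourier transform satisfies $\hat w(0)=1$ and $0<\hat w(\omega)\le e^{-\nu}$ for $|\omega|\ge\gamma/2$. Its mass outside $[-T,T]$, where $T=4\nu/\gamma$, is at most $2e^{-\nu}$. Define
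\[
\sM=\int w(t)\,e^{it\Delta}\,e^{-itH'}Oe^{itH}\,dt .
\]
Then $\sM\psi=\hat w(H'-E')O\psi$ and $\sM^*\psi'=\hat w(H-E)O^*\psi'$. Consequently,
\begin{equation}\label{singular}
\|\sM\psi-a\psi'\|\le e^{-\nu},\qquad\|\sM^*\psi'-a\psi\|\le e^{-\nu}.
\end{equation}

\emph{Localization.} Write $e^{-itH'}Oe^{itH}=(e^{-itH'}Oe^{itH'})\,\Gamma(t)$. The unitary $\Gamma(t)=e^{-itH'}e^{itH}$ is generated by $e^{-itH'}(H'-H)e^{itH'}$. Both $O$ and $H'-H=H'_Y-H_Y$ belong to $\cA(X)$. Let $Y=X^{+\ell}$. By (K1) and Duhamel's formula, replacing $H,H'$ by $H_Y,H'_Y$ changes the product by at most $C|X|(1+T|X|)e^{CT-\ell}$ for $|t|\le T$. With $\ell=C\nu$, the resulting integral $\sM_Y\in\cA(Y)$ satisfies $\|\sM-\sM_Y\|\le Ce^{-\nu}$.

\emph{Discretization.} The integrand of $\sM_Y$ is entire, and its norm has integral at most $e^{C|Y|}$ along the lines $\operatorname{Im}t=\pm1$. Its Fourier transform is therefore bounded by $e^{C|Y|-|\omega|}$. By Poisson summation, the Riemann sum with mesh $h$ differs from $\sM_Y$ by at most $e^{-\nu}$ if $1/h\ge C(|Y|+\nu)$. The same is true for the integral of $w$ alone. Take $h=2^{-l}T$ with $l=O(\log\nu)$, truncate the sum to $-2^l\le k<2^l$, and normalize its weights. This gives probabilities $\pi_k$ such that
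\[
\Big\|\sM_Y-\sum_k\pi_k\,e^{ikh\Delta}\,e^{-ikhH_Y'}\,O\,e^{ikhH_Y}\Big\|\le Ce^{-\nu}.
\]

\emph{The circuit.} Prepare $\sum_k\sqrt{\pi_k}\,|k\rangle$ by (K6). Apply $e^{ikhH_Y}$, then $V_0$, then $e^{ikh\Delta}e^{-ikhH_Y'}$, and invert the preparation. In terms of the binary digits of $k+2^l$, each of the two evolutions is a product of $l+2$ fixed or controlled evolutions, of total duration at most $3T$. We use Theorem \ref{sim} with $M=C\nu^d$ and $\delta=1/(2d)$. Their total depth is at most $C(T+\sqrt\nu\log\nu)\le C\nu$. Add a qubit whose amplitude of remaining $0$ is $1/(2a)$. The resulting circuit $V$ satisfies
\begin{equation}\label{encoded}
\|\langle0|V|0\rangle-\sM_Y/(2a)\|\le Ce^{-\nu}.
\end{equation}
By \eqref{singular} and Lemma \ref{amplify}, three uses of $V$ or $V^*$ map $\psi$ to $\psi'$ with error $Ce^{-\nu/2}$. This is at most $e^{-\mu}$ for $\nu=2\mu+C$. To make the circuit local, move every qubit of $Y$ to one site of $Y$ along its own path of ancillas, run the circuit at that site, and move the qubits back. This adds $C\mu$ to the depth and proves (a).

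If $\|H'-H\|\le\gamma/4$, then $\langle\psi,(H'-E')\psi\rangle\le\gamma/2$. Hence $|\langle\psi',\psi\rangle|^2\ge\frac12$, and $V_0=1$ is admissible. Let $\tilde\Delta$ be the difference of the ground-state energies of $G'$ and $G$, so that $|\tilde\Delta-\Delta|\le\gamma/2$. Form the integral $\sM$ with $G,G'$ in place of $H,H'$, keeping $\Delta$. It has the same localization $\sM_Y$. It satisfies \eqref{singular} for $\phi,\phi'$, with $a$ replaced by $\tilde a=\hat w(\tilde\Delta-\Delta)\langle\phi',O\phi\rangle$. We choose the phase of $\phi'$ so that $\tilde a\ge0$. The numbers $\|\sM_Y\phi\|^2$ and $\|\sM_Y\psi\|^2$ differ by at most $\zeta$. Therefore $|\tilde a-a|\le C(\zeta+e^{-\nu})$, and (b) follows from \eqref{encoded} and Lemma \ref{amplify}.
\end{proof}

From now on $m$ is an integer with $m\ge C\log(2n)$ for a sufficiently large constant $C$. We call $H$ and $H'$ \emph{adjacent} if $\|h_x-h'_x\|\le\gamma/4$ for all $x$, and if
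\[
\sum_{x\in S}h'_x+\sum_{x\notin S}h_x
\]
is $\gamma$-gapped for every $S\subseteq\Lambda$. These sums are called the \emph{hybrids} of $H$ and $H'$.

\begin{lem}\label{block}
Let $X_0$ be a box of diameter at most $3m$. Let $H^0,\dots,H^k$, with $k\le C\log m$, be Hamiltonians that have the same terms for $x\notin X_0$, and assume that consecutive ones are adjacent. Then a local circuit of depth at most $Cm$, with at most $m^C$ ancillas and supported in $X_0^{+Cm}$, maps the ground state of $H^0$ to that of $H^k$ with error $e^{-m}$.
\end{lem}

\begin{proof}
Pass from each $H^i$ to $H^{i+1}$ by changing one term at a time. To each change apply Lemma \ref{local} with $V_0=1$ and $\mu=(d+2)\log m$, using fresh ancillas. The errors add up to at most $Cm^d(\log m)\,m^{-d-2}\le\frac13$. Order the sites by their residue classes modulo $\lceil C\mu\rceil$, with $C$ so large that the circuits of one class have disjoint supports. They can then be run in parallel. The total circuit has depth at most $C\log^{d+2}m$ and is supported in $X=X_0^{+C\log m}$. Use it as $V_0$ in Lemma \ref{local}(a), now with $\mu=m$.
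\end{proof}

\subsection{The whole lattice}

We write $H\sim H'$ if a local circuit of depth at most $Cm$, with at most $m^C$ ancillas per site, maps the ground state of $H$ to that of $H'$ with error at most $Cn^Ce^{-cm}$. This relation is symmetric, and it can be composed a bounded number of times. Partition $\Lambda$ into \emph{tiles}, which are its intersections with the cubes of a grid of spacing $m$.

\begin{cor}\label{global}
Suppose that a Hamiltonian $H^S$ is given for every union $S$ of tiles. Suppose that, for each tile $Q\not\subseteq S$, the Hamiltonians $H^S$ and $H^{S\cup Q}$ are joined by a sequence as in Lemma \ref{block} with $X_0=Q^{+m}$. Then $H^\emptyset\sim H^\Lambda$. In particular, $H\sim H'$ if $H$ and $H'$ are adjacent.
\end{cor}

\begin{proof}
Color the tiles with a bounded number of colors, so that the sets $Q^{+Cm}$ of one color are disjoint. Add the tiles to $S$ color by color and apply Lemma \ref{block}. The circuits of one color run in parallel, and the total error is at most $ne^{-m}$. For the last assertion, let $H^S$ be the hybrids.
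\end{proof}

In the next lemma the hybrids are not assumed to be gapped.

\begin{lem}\label{tiny}
Let $v_x=v_x^*\in\cA(B(x,R))$ with $\|v_x\|\le m^{-d-1}$. If $H^u=H+u\sum_xv_x$ is $\gamma$-gapped for all $u\in[0,1]$, then $H\sim H^1$.
\end{lem}

\begin{proof}
Fix $u\in[0,1]$ and let $\psi$ be the ground state of $H$. We write $\approx$ for equality up to $Ce^{-cm}$. For a set $\cS$ of tiles, let $H^\cS$ be $H$ plus the terms $uv_x$ with $x$ in these tiles. Call $\cS$ \emph{small} if it has at most $k_0$ elements, where $k_0$ is a constant fixed below. Then $\|H^\cS-H\|\le k_0/m$. Since $m$ is large, $H^\cS$ is $\gamma/2$-gapped. Denote its ground state by $\psi^\cS$.

Lemma \ref{local}, with $\mu=m$, $V_0=1$ and gap $\gamma/2$, applies to each pair $\cS,\cS\cup\{Q\}$ of small sets. Its circuit is supported in a set $Y_Q=Q^{+Cm}$, which we take independent of $u$, $\cS$ and $k_0$. It follows that
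\begin{equation}\label{lppl}
\psi^\cS\approx\psi^{\cS'}\ \text{ as states on }\ \Lambda\setminus\bigcup_{Q\in\cS'\setminus\cS}Y_Q,\qquad\text{for small }\cS\subseteq\cS'.
\end{equation}

\emph{The circuit.} Call two distinct tiles close if their sets $Y_Q$ intersect. Color the tiles with a bounded number of ordered colors, so that close tiles have different colors. Let $\cS(Q)$ consist of the tiles that are close to $Q$ and have a smaller color. Let $V_Q$ be the circuit for the pair $\cS(Q),\cS(Q)\cup\{Q\}$, with its own ancillas. Let $V$ apply all the $V_Q$ in order of increasing color, and put $\Phi=V(\psi\otimes0)$. Fix a constant $\kappa\ge1$ such that the depth of $V$ is at most $\kappa m-R$.

Call $\cS$ \emph{closed} if $\cS(Q)\subseteq\cS$ for every $Q\in\cS$. In that case the factors $V_Q$ with $Q\in\cS$ can be moved so that they act before all the others. If $\cS$ is also small, they map $\psi\otimes0$ to a vector $\approx\psi^\cS\otimes0$, up to a phase. Indeed, when $V_Q$ is applied, the set of tiles already treated consists of $\cS(Q)$ and of tiles that are not close to $Q$. By \eqref{lppl}, Lemma \ref{local}(b) applies with $\zeta\approx0$.

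Let $\cS_x$ be the smallest closed set containing all tiles $Q$ for which $Y_Q$ meets $B(x,4\kappa m)$. Its cardinality is bounded, because the number of colors is bounded. Choose $k_0$ so that all the sets $\cS_x$ and $\cS(Q)\cup\{Q\}$ are small. The factors with $Q\notin\cS_x$ do not act on $B(x,4\kappa m)$. Hence
\begin{equation}\label{looks}
\Phi\approx\psi^{\cS_x}\otimes0\ \text{ as states on }B(x,4\kappa m),\text{ including its ancillas.}
\end{equation}
Moreover, $H^{\cS_x}$ and $H^u$ have the same terms $h^u_y$ for $y\in B(x,4\kappa m)$.

\emph{The energy of $\Phi$.} The variance of $H^u$ in $\Phi$ is $\sum_{x,y}\Cov_\Phi(h^u_y,h^u_x)$. If $|x-y|>3\kappa m$, the operators $V^*h^u_xV$ and $V^*h^u_yV$ have supports at distance at least $m$. Their covariance in $\psi\otimes0$ is $\approx0$ by (K2). If $|x-y|\le3\kappa m$, we use \eqref{looks} to replace $\Phi$ by $\psi^{\cS_x}$. This vector is an eigenvector of $H^{\cS_x}$, so its covariances of $h_x^u$ with all the terms of $H^{\cS_x}$ add up to zero. Those with $|x-y|>3\kappa m$ are $\approx0$, again by (K2). Thus there is a number $\zeta\le Cne^{-cm}$, independent of $u$, such that
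\[
\operatorname{Var}_\Phi(H^u)\le\zeta^2,\qquad|\langle\Phi,H^u\Phi\rangle-e(u)|\le\zeta,\qquad
e(u):=\sum_x\langle\psi^{\cS_x},h^u_x\psi^{\cS_x}\rangle .
\]
In particular, $e(u)$ lies within $2\zeta$ of the spectrum of $H^u$.

Let $E(u)$ be the ground-state energy of $H^u$. The function $e(u)-E(u)$ is continuous, vanishes at $u=0$, and avoids the interval $(2\zeta,\gamma-2\zeta)$. This interval is nonempty because $m\ge C\log(2n)$. Hence $e(1)-E(1)\le2\zeta$. For $u=1$, the lattice qubits of $\Phi$ are therefore in the ground state of $H^1$ with probability at least $1-3\zeta/\gamma$. By \eqref{looks}, all ancillas are $0$ with probability at least $1-Cne^{-cm}$. These two facts give the assertion.
\end{proof}

\section{Control of the gap, and proof of the main result}\label{sec-main}

We need a weighted version of the stability theorems of \cite{BHM,MZ}. The proof follows their strategy; see also \cite{BDDF}. A \emph{profile} is a function $\lambda:\Lambda\to(0,1]$ such that
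\begin{equation}\label{profile}
\lambda_x\le2(1+|x-y|)^{d+1}\lambda_y\qquad\text{for all }x,y.
\end{equation}

\begin{lem}\label{stable}
Let $\Omega$ be regular, with terms $p_x$, and let $\lambda$ be a profile. Let $G$ be the sum of a quasi-local family. Assume that $G$ is $\gamma$-gapped, that $G\Omega=0$, and that $G\ge\sum_x\lambda_xp_x$. Let $(v_x)$ be quasi-local. There is $\eta_0>0$ such that, if $\max_x\|v_x\|\le\eta_0$, then $G+\sum_x\lambda_xv_x$ is $\gamma/2$-gapped. The number $\eta_0$ depends only on $d,\gamma,\kappa_0$ and the constants of the two families, and not on $\lambda$.
\end{lem}

\begin{proof}
Put $G(u)=G+u\sum_x\lambda_xv_x$. Suppose that $G(u)$ is $\gamma/4$-gapped on an interval $[0,u_*]\subseteq[0,1]$, and let $U(u)$ be the spectral flow for this gap. By \eqref{flow},
\[
U(u)^*G(u)U(u)=G+\int_0^u\sum_x\lambda_x\,y_x(u')\,du',\qquad y_x(u)=U(u)^*\mathcal F_u(v_x)U(u).
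\]
By (K3), the generator of $U$ is the sum of a quasi-local family, and $(y_x)$ is quasi-local. The constants do not depend on $\lambda$, $u_*$ or $\eta_0$. We have $\|y_x\|\le C\eta_0$, and (K4) gives $y_x\Omega=\omega_x\Omega$ for real numbers $\omega_x$. For small $\eta_0$, Lemma \ref{form} yields
\[
\pm\sum_x\lambda_x(y_x-\omega_x)\le\tfrac12\sum_x\lambda_xp_x\le\tfrac12G .
\]
After subtraction of a scalar, $U(u)^*G(u)U(u)$ therefore annihilates $\Omega$ and is bounded below by $G/2$. So $G(u)$ is in fact $\gamma/2$-gapped on $[0,u_*]$. Since the eigenvalues are continuous in $u$, the largest admissible $u_*$ equals $1$.
\end{proof}

\begin{thm}\label{main}
Let $H(s)$ be a gapped path satisfying (A) or (B), and let $0<\eps\le\frac12$. There is a local circuit of depth at most $C\log(n/\eps)$, with at most $C\log^C(n/\eps)$ ancillas per site, that maps $\psi(0)$ to $\psi(1)$ with error $\eps$.
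\end{thm}

\begin{proof}
Take $m=\lceil C\log(n/\eps)\rceil$ with $C$ large. It suffices to prove $H(0)\sim H(1)$.

\emph{Case (B).} Divide $[0,1]$ into a bounded number of intervals on which each term varies by at most $\min\{\eta,\gamma/4\}$. The Hamiltonians at consecutive division points are adjacent, and Corollary \ref{global} applies. This argument only needs the terms to be uniformly Lipschitz in $s$.

\emph{Case (A).} Let $p_x$ be the terms in Definition \ref{regular} for $\Omega=\psi(0)$, and let $U(s)$ be the spectral flow of $H(s)$. For an integer $\ell\ge R$, put
\[
\tilde p_x(s)=U(s)p_xU(s)^*,\qquad k_x(s)=\bE_{x,\ell}\,\tilde p_x(s).
\]
By (K3), the family $(\tilde p_x(s))$ is quasi-local. Its derivative in $s$ is a commutator with the sum of a quasi-local family, and is therefore uniformly bounded. So the operators $k_x(s)$ have range $\ell$ and norm at most $1$, they are uniformly Lipschitz in $s$, and $k_x(0)=p_x$.

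Let $\delta_x\in\cA(B(x,\ell))$ be self-adjoint with $\|\delta_x\|\le e^{-\ell}$. The family
\[
v_x=U(s)^*\big(k_x(s)+\delta_x-\tilde p_x(s)\big)U(s)
\]
is quasi-local with constants independent of $\ell$, and $\max_x\|v_x\|$ tends to zero uniformly as $\ell\to\infty$. Let $E(s)$ be the ground-state energy of $H(s)$, let $a\in[0,1]$, and let $\lambda$ be a profile. If $a=1$ or $\lambda\equiv1$, the operator
\[
G=a\,U(s)^*(H(s)-E(s))U(s)+\sum_x\lambda_xp_x
\]
satisfies the hypotheses of Lemma \ref{stable}. Hence we can fix a constant $\ell$ such that
\begin{equation}\label{allgaps}
aH(s)+\sum_x\lambda_x\big(k_x(s)+\delta_x\big)\ \text{ is $\gamma/2$-gapped whenever $a=1$ or $\lambda\equiv1$.}
\end{equation}
Write $H=H(1)$ and $k_x=k_x(1)$. We apply Section \ref{sec-move}, with range $\ell$ and gap $\gamma/2$, in three steps.

\emph{Step 1.} Take $\lambda\equiv1$ and $\delta_x=0$. First let $s$ run from $0$ to $1$ at $a=0$, and then let $a$ run from $0$ to $1$ at $s=1$. By \eqref{allgaps} this path is stably gapped, with $\eta=e^{-\ell}$. It starts at $\sum_xp_x$, which has the same ground state as $H(0)$. By case (B),
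\[
H(0)\sim H+\sum_xk_x .
\]

\emph{Step 2.} For a union $S$ of tiles, put
\[
\lambda^S_x=\min\{m,\,1+\dist(x,\Lambda\setminus S)\}^{-d-1},\qquad H^S=H+\sum_x\lambda^S_xk_x,
\]
where $\dist(x,\emptyset)=\infty$. The function $\lambda^S$ satisfies \eqref{profile} without the factor $2$. For a tile $Q$ we have $m^{-d-1}\le\lambda^{S\cup Q}\le\lambda^S\le1$, and the two functions agree outside $Q^{+m}$. Interpolate between them by the functions $(\lambda^S)^{1-i/k}(\lambda^{S\cup Q})^{i/k}$, $0\le i\le k$. These also satisfy \eqref{profile} without the factor $2$. For $k=\lceil C\log m\rceil$, consecutive ones differ by a factor of at most $1+\min\{1,\gamma/8\}$. So every function that equals one or the other of them at each site is a profile. By \eqref{allgaps}, the corresponding Hamiltonians are adjacent. Corollary \ref{global} gives
\[
H+\sum_xk_x=H^\emptyset\sim H^\Lambda=H+m^{-d-1}\sum_xk_x .
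\]

\emph{Step 3.} Constant functions with values in $(0,1]$ are profiles. By \eqref{allgaps} and the gap of $H$, the Hamiltonian $H+um^{-d-1}\sum_xk_x$ is $\gamma/2$-gapped for $0\le u\le1$. Lemma \ref{tiny} gives $H^\Lambda\sim H$.
\end{proof}

It remains to show that the depth is optimal. As in \cite{MSWC}, we compare correlations with the light cone.

\begin{prop}\label{lower}
For every $d$ there is a gapped path that starts at a product state and satisfies (B), with the following property. Every local circuit that maps $\psi(0)$ to $\psi(1)$ with error $\eps\le\frac14$ has depth $D\ge c\min\{N,\log(n/\eps)\}-C$, whatever the number of ancillas.
\end{prop}

\begin{proof}
Let $q=1$ and let $\mathbf e$ be the first coordinate vector. Let $\mu_\beta(\sigma)\propto\exp(\beta\sum_x\sigma_x\sigma_{x+\mathbf e})$ be the law of independent Ising chains in the direction $\mathbf e$, with free ends. The vector $\sum_\sigma\sqrt{\mu_\beta(\sigma)}\,|\sigma\rangle$ is annihilated by
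\[
h_x=\exp\!\big(-\beta\sigma^3_x(\sigma^3_{x-\mathbf e}+\sigma^3_{x+\mathbf e})\big)-\sigma^1_x,
\]
where missing neighbors are omitted. By the Perron--Frobenius theorem it is the ground state of $\sum_xh_x$. It is a product state for $\beta=0$. By (K5), the path $\beta=s\beta_0$ is stably gapped if $\beta_0>0$ is a small constant. Put $\mu=\mu_{\beta_0}$ and $z=\tanh\beta_0$.

Let $\mu'$ be the law of the spins $\sigma^3_x$ in the output of the circuit. Its total variation distance from $\mu$ is at most $\eps$. Under $\mu'$, sets of spins at distance at least $r=2D+1$ are independent. If $r>N/2$ there is nothing to prove. Otherwise, there are at least $n/2$ pairs $x$, $y=x+r\mathbf e$ in $\Lambda$. Let $b_x$ be the mean of $\sigma_x$ under $\mu'$, and let $\Xi$ be the average over these pairs of
\[
\sigma_x\sigma_y-\tfrac12(b_x\sigma_x+b_y\sigma_y).
\]
The mean of $\Xi$ under $\mu$ is $z^r$. Its mean under $\mu'$ is the average of $-\frac12(b_x-b_y)^2$, which is not positive. Since $|\Xi|\le2$, we get $z^r\le4\eps$.

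The variance of $\Xi$ is at most $Cr^d/n$ under both laws. For $\mu'$ this follows from independence, and for $\mu$ from the exponential decay of correlations in an Ising chain. If $z^r$ exceeded four times both standard deviations, the event $\Xi>z^r/2$ would have probability at least $\frac34$ under $\mu$ and at most $\frac14$ under $\mu'$. This contradicts $\eps\le\frac14$. Hence $z^{2r}\le Cr^d/n$. The two bounds on $z^r$ imply $r\ge c\log(n/\eps)-C$.
\end{proof}

\appendix
\section{Appendix}

The first lemma is a form of oblivious amplitude amplification \cite{BCCKS}.

\begin{lem}\label{amplify}
Let $V$ be unitary, let $\Pi,\Pi'$ be orthogonal projections, and let $\phi,\phi'$ be unit vectors in their respective ranges. Assume that $\|\Pi'V\phi-\frac12\phi'\|\le\zeta$ and $\|\Pi V^*\phi'-\frac12\phi\|\le\zeta$. Then
\[
V_1=-V(1-2\Pi)V^*(1-2\Pi')V\qquad\text{satisfies}\qquad\|V_1\phi-\phi'\|\le\sqrt{20\zeta}.
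\]
\end{lem}

\begin{proof}
Put $O=\Pi'V\Pi$. Multiplying out gives $\Pi'V_1\Pi=3O-4OO^*O$. The hypotheses and $\|O\|\le1$ give $\|OO^*O\phi-\frac18\phi'\|\le\frac74\zeta$. Hence $\|\Pi'V_1\phi-\phi'\|\le10\zeta$, and $\operatorname{Re}\langle\phi',V_1\phi\rangle\ge1-10\zeta$. Since $V_1\phi$ is a unit vector, the claim follows.
\end{proof}

\begin{lem}\label{clock}
Suppose that a network of size $s$ realizes $U$, and that its running time is at most $t\ge1$ with probability $p$. There is a circuit $V$ of depth $O(t+\log s)$ on $O(st)$ qubits, with a flag among its ancillas, such that
\[
|1\rangle\langle1|_{\rm flag}\,V(\psi\otimes0)=U\psi\otimes\chi\quad\text{for all }\psi,\qquad\|\chi\|^2=p,
\]
where $\chi$ does not depend on $\psi$.
\end{lem}

\begin{proof}
Give every wire its own qubit. For every wire and every integer time up to $t$, add a bit that records whether the wire has been reached by that time. At time $0$ exactly the input wires have been reached.

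In one unit of time, each node reads the bits of its wires. It acts if its inputs have been reached and none of its outputs has; for a merge, one input is enough. It then performs its operation and swaps the qubits onto the appropriate output wires. The bits for the next time are written accordingly. A measurement is performed by copying the qubit, in the computational basis, to a fresh ancilla. All of this is a unitary on a bounded number of qubits for each node, and each qubit is used by at most two nodes. So one unit of time takes bounded depth.

At the end, set the flag to $1$ if all output wires, including those of the ancillas, have been reached. Then swap the data outputs with the data inputs. Decompose the final vector according to the recorded outcomes. The components with flag $1$ correspond exactly to the sequences $\omega$ with running time at most $t$. Each is the product of $c(\omega)U\psi$ and a basis vector that depends only on $\omega$, and these basis vectors are distinct. Summing them gives the claim.
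\end{proof}

The last lemma bounds block-diagonal terms by a sum of local terms $p_x$, as in \cite{BHM,MZ}. For a product state, the inequality \eqref{localgap} used in it is Lemma A.1 of \cite{DFPR}.

\begin{lem}\label{form}
Let $\Omega$ be regular, let $\lambda$ be a profile, and let $(y_x)$ be quasi-local with $y_x\Omega=0$ and $\|y_x\|\le\eta$. Then
\[
\pm\sum_x\lambda_xy_x\le b(\eta)\sum_x\lambda_xp_x,
\]
where $b(\eta)\to0$ as $\eta\to0$. The function $b$ depends only on $d$, $\kappa_0$ and the constants of the family.
\end{lem}

\begin{proof}
Fix $x$. Put $z_0=0$ and $z_r=(1-\sP_{x,r})(\bE_{x,r}y_x)(1-\sP_{x,r})$ for $r\ge1$. Since $y_x\Omega=0$, we have $\|(\bE_{x,r}y_x)\Omega\|\le\|y_x-\bE_{x,r}y_x\|$. By \eqref{ltqo} and quasi-locality,
\[
\|y_x-z_r\|\le\min\{2\eta,\,Ce^{-cr^\vartheta}\}
\]
for some $\vartheta>0$. Hence $y_x=\sum_{r\ge1}(z_r-z_{r-1})$, and the $r$-th term has norm at most $b_r=\min\{4\eta,Ce^{-cr^\vartheta}\}$. Because $\sP_{x,r}$ decreases with $r$, this self-adjoint term is annihilated by $\sP_{x,r}$ from both sides. Thus \eqref{localgap} gives
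\[
\pm(z_r-z_{r-1})\le b_r(1-\sP_{x,r})\le\kappa_0r^{\kappa_0}b_r\sum_{x'\in B(x,\kappa_0r)}p_{x'}.
\]
Multiply by $\lambda_x$, bound $\lambda_x$ by $Cr^{d+1}\lambda_{x'}$ using \eqref{profile}, and sum over $x$ and $r$. The claim follows with $b(\eta)=C\sum_rr^{\kappa_0+2d+1}b_r$, which tends to zero by dominated convergence.
\end{proof}

\end{document}
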